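# Thurston's convex core conjectures for all finitely generated Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hyperbolic 3-manifold with finitely generated non-abelian fundamental group is determined by its topology, cusps and ending laminations, together with the induced metric on the boundary of its convex core. If the manifold is not Fuchsian, then on any set of boundary components the induced metric may be replaced by the bending lamination or by the conformal structure at infinity. Cusps, compressible boundary and degenerate ends are all allowed.

## 1. Introduction

Let $\Gamma\subset PSL_2\mathbb C$ be a finitely generated, torsion-free, non-elementary Kleinian group with domain of discontinuity $\Omega\neq\emptyset$. By Ahlfors' finiteness theorem, $S=\Omega/\Gamma=S_1\sqcup\dots\sqcup S_k$ has finite type. Write $\mathcal T(S)=\prod\mathcal T(S_j)$ for its Teichmüller space and $\mathcal{ML}(S)$ for its space of compactly supported measured laminations.

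Each $\tau\in\mathcal T(S)$ determines a quasiconformal deformation $\Gamma_\tau$ with conformal boundary $\tau$. The boundary of the convex core $C$ of $\mathbb H^3/\Gamma_\tau$ has an induced metric $m(\tau)\in\mathcal T(S)$ and a bending lamination $\lambda(\tau)\in\mathcal{ML}(S)$. Call $\tau$ *Fuchsian* if $C$ has empty interior. In that case both sides of $C$ count as boundary, and $\lambda(\tau)$ is a possibly empty multicurve with weights $\pi$.

Thurston conjectured that the induced metric determines the group, and that the bending lamination does so outside the Fuchsian case.

### Previous results

* Series [Se] proved the bending conjecture for quasifuchsian once-punctured torus groups. Bonahon and Otal [BO] proved it for geometrically finite groups bent along multicurves.
* Dular and Schlenker [DS1] proved it for convex co-compact groups. Dular [D2] extended this to all geometrically finite groups.
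* Dular [D1] treated closed surface groups whose top end is geometrically finite without cusps. Such a group is determined by its top bending lamination and its classical bottom end invariants. The general geometrically infinite case is left open in [D1] and [D2].
* Dular and Schlenker [DS2] recently proved the induced metric conjecture, with infinitesimal rigidity, for convex co-compact groups.

### New results

Let $\mathrm{Eq}_\mu$ be the earthquake along $\mu$ and $\mathrm{gr}_\mu$ conformal grafting. For $z=t+ih$ with $h\ge0$, and for $z=\infty$, put
$$\Phi_z(m,\lambda)=\mathrm{gr}_{h\lambda}(\mathrm{Eq}_{t\lambda}m),\qquad \Phi_\infty(m,\lambda)=\lambda .$$
For a convex core boundary, $z=0$, $i$, $\infty$ give respectively the induced metric, the conformal boundary and the bending lamination. Choose one such parameter for each component, $\mathbf z=(z_1,\dots,z_k)$, and set
$$\Psi_{\mathbf z}(\tau)=\big(\Phi_{z_j}(m_j(\tau),\lambda_j(\tau))\big)_{j=1}^k .$$

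**Theorem 1.** *For every $\Gamma$ as above:*

*(a) If $\operatorname{Im}z_j>0$ for all $j$, then $\Psi_{\mathbf z}$ is a $C^1$ diffeomorphism of $\mathcal T(S)$.*

*(b) For every $\mathbf z$, if $\tau$ is not Fuchsian and $\Psi_{\mathbf z}(\tau')=\Psi_{\mathbf z}(\tau)$, then $\tau'=\tau$. In particular, $\tau\mapsto\lambda(\tau)$ is an open embedding of the non-Fuchsian locus in $\mathcal{ML}(S)$.*

*(c) The map $\tau\mapsto m(\tau)$ is a $C^1$ homeomorphism of $\mathcal T(S)$. Its derivative is invertible at non-Fuchsian points.*

**Corollary 2.** *Let $N,N'$ be complete oriented hyperbolic 3-manifolds with finitely generated non-abelian fundamental groups. Let $f:N\to N'$ be an orientation-preserving homeomorphism that matches cusps, geometrically finite ends, and degenerate ends with their ending laminations. Then $f$ is homotopic to an isometry in each of the following cases:*

1. *$f$ matches the marked induced metrics on the convex core boundaries.*
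2. *$N$ is not Fuchsian, and on each geometrically finite end $f$ matches the bending lamination, the induced metric or the conformal boundary. The choice may depend on the end.*

The main step is an inequality. Let $\varpi$ be the Weil–Petersson symplectic form, normalised as in §2. Identify a tangent vector $u\in T_\tau\mathcal T(S)$ with its class in $H^1(\Gamma_\tau;\mathfrak{sl}_2\mathbb C)$. Let $\|u\|_C^2$ be the infimum of $\int_C|\omega|^2$ over smooth closed forms $\omega$ representing $u$ near $C$.

**Theorem 3.** *For all $\tau$ and $u$,*
$$\varpi\big(dm(iu),dm(u)\big)\ \ge\ \|u\|_C^2 .$$
*The right side is positive if $u\ne0$ and $\tau$ is not Fuchsian.*

**Corollary 4.** *Let $\mu_1,\dots,\mu_r\in\mathcal{ML}(S)$ be non-zero with disjoint supports. Let $A\subset(0,\infty)^r$ be the set of $\xi$ such that $\sum\xi_p\mu_p=\lambda(\tau)$ for a non-Fuchsian $\tau$. Then $A$ is open, the lengths $\ell_p=\ell_{\mu_p}(m(\tau))$ are $C^1$ functions of $\xi\in A$, and $(\partial\ell_p/\partial\xi_q)$ is negative definite.*

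Theorem 1 extends bending uniqueness from the classes in [D1, D2] to all finitely generated groups. It extends [DS2] to groups with cusps and degenerate ends. It also covers arbitrary mixtures of boundary data. Corollary 4 extends the theorem of Choi and Series [CS] to irrational laminations and degenerate ends. For the punctured torus it gives the non-vanishing of the derivative, which [Se, §5] leaves undecided.

None of the earlier uniqueness theorems listed above is used. The comparison with [DS2] is based on its abstract, and no priority is claimed in the convex co-compact case. We do not determine the image of the bending map.

### Method and credits

We define a quadratic form on the tangent bundle of the space of projective structures. It is non-positive on vectors that fix the conformal structure (§5) and non-negative on deformations of the 3-manifold (§§6–7). Together with the cases of strict inequality, this makes $\Psi_{\mathbf z}$ a local diffeomorphism when all $\operatorname{Im}z_j>0$. The other values of $\mathbf z$ are reached as limits (§8).

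Several ideas are borrowed.

* The maps $\Phi_z$ are McMullen's complex earthquakes [M2].
* The use of limits of homeomorphisms, and the rescaling by earthquakes in §8, come from [DS1].
* The integration by parts in §6 is of the kind used by Hodgson and Kerckhoff [HK]. Its use in degenerate ends follows Brock and Bromberg [BB].
* Proposition 4.1 is a version of results of Bonahon [Bo] and Krasnov and Schlenker [KS]. We prove it directly.
* Proposition 5.1 is a quantitative form, for multicurves, of the local injectivity of grafting due to Scannell and Wolf [SW].

## 2. Background

In §§2–5, $S$ is a connected surface of finite type. Multicurves are weighted and may be empty. They are dense in $\mathcal{ML}$.

### The flat bundle

Let $\mathfrak g=\mathfrak{sl}_2\mathbb C$, and orient $\mathbb H^3$ so that its boundary has the complex orientation. At $x\in\mathbb H^3$, identify $\mathfrak g$ with $T_x\mathbb H^3\otimes\mathbb C$, the real vectors being the infinitesimal translations through $x$. Extend the dot and cross products complex bilinearly.

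The flat $\mathfrak g$-bundle $E$ of a hyperbolic 3-manifold is then its complexified tangent bundle, with
$$ds(U)=\nabla_Us+i\,U\times s,\qquad [s,s']=i\,s\times s'. \tag{2.1}$$
The dot product is flat, and wedge products of $E$-valued forms are taken using it. Norms are the Hermitian ones. A closed $E$-valued 1-form satisfies
$$d^\nabla\omega(U,U')=-i\big(U\times\omega(U')-U'\times\omega(U)\big). \tag{2.2}$$

Let $\nu$ be the positive unit normal of $\mathbb H^2\subset\mathbb H^3$. Along $\mathbb H^2$ we have $\mathfrak{sl}_2\mathbb R=T\mathbb H^2\oplus i\mathbb R\nu$. Vectors $a,b\in T_m\mathcal T(S)$ are represented by compactly supported closed $\mathfrak{sl}_2\mathbb R$-valued forms $\alpha_a,\alpha_b$. Put
$$\varpi(a,b)=-\int_S\alpha_a\wedge\alpha_b .$$
This is a non-zero multiple of the Weil–Petersson form [Go]. On a disconnected surface we sum over the components.

### Standard results used

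**(B1) Projective structures** [KP, M2, Hu, Lu]. Let $\mathcal P(S)\to\mathcal T(S)$ be the bundle of projective structures whose Schwarzian, relative to the Fuchsian structure, has at most simple poles at the punctures. Thurston's grafting map $\mathrm{Gr}:\mathcal T\times\mathcal{ML}\to\mathcal P$ is a homeomorphism.

Holonomy identifies $\mathcal P$ locally biholomorphically with the space of irreducible characters that are parabolic at the punctures. So traces provide local coordinates, and $T_Z\mathcal P$ is the image of $H^1_c(S;E)$ in $H^1(S;E)$.

For a Kleinian group, the projective structure at infinity is $Z(\tau)=\mathrm{Gr}(m(\tau),\lambda(\tau))$. The map $\tau\mapsto Z(\tau)$ is a holomorphic section.

**(B2) Quakebends** [EM, Ko, M2]. The surface $Z=\mathrm{Gr}(m,\lambda)$ has its Thurston metric and a 1-Lipschitz collapsing map $\pi:Z\to(S,m)$. Put $B=\pi^{-1}|\lambda|$. For a multicurve, $B$ is a union of flat cylinders. The transverse measure pulls back to a bounded closed 1-form $\theta$, defined up to sign and zero off $B$.

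Let $X\in\mathfrak{sl}_2\mathbb R$ be the unit translation along a lifted leaf. Orient it so that $(X,e_2,\nu)$ is a positive frame, where $e_2$ crosses the leaf in the direction in which $\theta$ is positive. Then $X\theta$ is well defined.

Let $j$ be the holonomy of $m$. For $z\in\mathbb C$, the quakebend cocycle $G:\tilde Z\to PSL_2\mathbb C$ and the quakebend representation $\rho_z$ are given by
$$G^{-1}dG=zX\theta,\qquad G(y_0)=1,\qquad \rho_z(\gamma)=G(\gamma y_0)j(\gamma).$$
The representation is continuous in $(z,m,\lambda)$ and analytic in $(z,m)$. Its derivatives in $(z,m)$ are continuous in all variables.

We choose the handedness of earthquakes so that $\rho_t$ is the holonomy of $\mathrm{Eq}_{t\lambda}m$. For $z=t+ih$ with $h\geq 0$, $\rho_z$ is then the holonomy of
$$\mathrm{Gr}_z(m,\lambda):=\mathrm{Gr}(\mathrm{Eq}_{t\lambda}m,h\lambda).$$

**(B3) Earthquakes** [Ke, T1, T2]. Let $V_\lambda$ be the earthquake vector field, which is represented by the current $X\,d\lambda$. Wolpert's duality reads $\varpi(a,V_\lambda)=-d\ell_\lambda(a)$, so earthquakes preserve $\varpi$.

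The map $(m,\lambda)\mapsto V_\lambda(m)$ is a homeomorphism $\mathcal T\times\mathcal{ML}\to T\mathcal T$. For fixed $m$, the map $\mu\mapsto\mathrm{Eq}_\mu m$ is a homeomorphism $\mathcal{ML}\to\mathcal T$. For simple closed curves $\gamma$,
$$|\ell_\gamma(\mathrm{Eq}_\mu m)-i(\mu,\gamma)|\le\ell_\gamma(m). \tag{2.3}$$
See [DS1, §4.1] for (2.3). Its proof takes place in the annular cover of $\gamma$ and is unaffected by cusps.

**(B4) Analytic tameness** ([Ca] with [Ag, CG]). The convex core of a finitely generated Kleinian group is exhausted by compact sets $C_n$ such that the 1-neighbourhoods of $\partial C_n$ have uniformly bounded volume.

**(B5) Length of the bending lamination** [BC]. The length of the bending lamination is bounded in terms of $\chi(\partial C)$ and a positive lower bound for the injectivity radius of the boundary of the convex hull in $\mathbb H^3$.

We also need an elementary lemma.

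**Lemma 2.1.** *Let $s$ be a section of $E$ over a totally geodesic cusp, or over a surface equidistant from one. If $ds$ is bounded, so is $s$.*

*Proof.* Normal projection reduces us to the cusp $\{y\ge y_0\}/(x\mapsto x+1)$. Write $s(x,y)$ as the vector field
$$\big(s_0y+s_1(w-x)+s_2(w-x)^2/y\big)\partial_w .$$
Its norm is comparable to $|(s_0,s_1,s_2)|$.

The difference $s(x+1,y)-s(x,y)$ has norm $O(1/y)$. By equivariance, its coordinates are $\big((s_2/y-s_1)/y,\,-2s_2/y,\,0\big)$. So $s_1$ and $s_2$ are bounded. Evaluating $\partial_ys$ at $w=x$ gives $\partial_y(ys_0)=O(1)$, so $s_0$ is bounded. ∎

## 3. Forms adapted to a lamination

By (2.1), an $\mathfrak{sl}_2\mathbb R$-valued section over $(S,m)$ has tangential differential exactly when it has the form
$$s_g=\nabla g\times\nu+ig\nu$$
for a real function $g$. In that case $ds_g(U)=(\nabla_U\nabla g-gU)\times\nu$. Along a geodesic with unit tangent $X$, write $X^\perp=X\times\nu$. Then
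$$s_g\cdot X^\perp=g',\qquad ds_g(X)\cdot X^\perp=g''-g. \tag{3.1}$$

**Lemma 3.1.** *Let $c\in T_m\mathcal T$, $\lambda\in\mathcal{ML}$ and $\eta>0$. Then $c$ is represented by a smooth, closed, compactly supported form $\alpha:TS\to TS$ with $\operatorname{tr}\alpha=0$, such that $\psi:=\alpha(X)\cdot X^\perp$ satisfies $|\psi|\le\eta$ on $|\lambda|$. If $\lambda$ is a multicurve, one can take $\eta=0$.*

*Proof.* For a tangent field $s$, the normal part of $ds(U)$ is $iU\times s$. So the normal part of any compactly supported representative can be removed by adding $ds$, with $s$ determined pointwise. The normal part of (2.2) then gives $\operatorname{tr}\alpha=0$.

Adding $ds_g$ changes $\psi$ by $g''-g$. The leafwise convolution $g_0=\frac12e^{-|t|}*\psi$ solves $g_0''-g_0=-\psi$. It is smooth along leaves, and its leafwise derivatives are continuous on $|\lambda|$. For a multicurve, extend $g_0$ smoothly.

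In general it suffices to approximate $g_0$, in the leafwise $C^2$ norm, by smooth functions on $S$. By a partition of unity we may work in a small box, where the leaves are graphs over a coordinate $x$. They are indexed by a compact totally disconnected set. Divide this set into finitely many small clopen pieces. Near the leaves of each piece, use the function of $x$ given by $g_0$ on one of those leaves. ∎

**Lemma 3.2.** *With $\alpha$ as in Lemma 3.1, the derivative of $\rho_z$ in the direction $c$, with $\lambda$ fixed, is represented on $Z$ by the closed form*
$$\mathrm{Ad}(G)\big(\pi^*\alpha+zY\theta\big).$$
*Here $Y$ is an $\mathfrak{sl}_2\mathbb R$-valued section over $|\lambda|$, changing sign with $X$, such that $Y\cdot X=0$ and $|Y|\le2\eta$.*

*Proof.* Dots denote derivatives in the direction $c$. Write $\alpha=d\kappa$ on $\mathbb H^2$, where $\kappa(\gamma x)=\mathrm{Ad}(j(\gamma))\kappa(x)+\dot j(\gamma)j(\gamma)^{-1}$. Since $G(\gamma y)=\rho_z(\gamma)G(y)j(\gamma)^{-1}$, the locally Lipschitz map
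$$K=\dot GG^{-1}+\mathrm{Ad}(G)(\kappa\circ\pi)$$
satisfies $K(\gamma y)=\mathrm{Ad}(\rho_z(\gamma))K(y)+\dot\rho_z(\gamma)\rho_z(\gamma)^{-1}$. So $dK$ represents the derivative. It has the stated form, with $Y=\dot X+[X,\kappa]$.

The section $Y$ is equivariant and continuous, hence bounded. It is orthogonal to $X$ because $X\cdot X=1$. Along a leaf, $dY(X)=[X,\alpha(X)]=-i\psi\nu$. Writing $Y=y_1X^\perp+iy_2\nu$, this says
$$y_2=y_1',\qquad y_1''-y_1=-\psi .$$
Hence $y_1=\frac12e^{-|t|}*\psi$, and $|y_1|,|y_2|\le\eta$. ∎

## 4. Differentiability

Give $\mathcal T\times\mathcal{ML}$ the smooth structure of $T\mathcal T$, using (B3). In a chart, a tangent vector at $(m,\lambda)$ is a pair $(\dot m,\dot V)$. We record it as
$$(a,b)=\big(\dot m,\ \dot V-\partial_mV_\lambda(\dot m)\big)\in T_m\mathcal T\oplus T_m\mathcal T .$$
Thus $b=0$ means tangency to $\mathcal T\times\{\lambda\}$. Let $D^z:T_m\mathcal T\otimes\mathbb C\to T\mathcal P$ be the complex-linear extension of the derivative of $\mathrm{Gr}_z(\cdot,\lambda)$.

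**Proposition 4.1.** *For $\operatorname{Im}z\ge0$, the map $\mathrm{Gr}_z$ is $C^1$, and $d\mathrm{Gr}_z(a,b)=D^z(a+zb)$.*

*Proof.* Lift to $SL_2\mathbb C$, fix $\gamma$, and put $F(m,\lambda)=\operatorname{tr}\rho_z(\gamma)$. Let $m_n\to m$ and $\lambda_n,\lambda_n'\to\lambda$, and put $v_n=V_{\lambda'_n}(m_n)-V_{\lambda_n}(m_n)$. We will show that
$$F(m_n,\lambda_n')-F(m_n,\lambda_n)=z\,\partial_mF(m,\lambda)(v_n)+o(|v_n|). \tag{4.1}$$
Since $\partial_mF$ and $\partial_mV_\lambda$ are continuous, (4.1) implies that $F$ is everywhere strictly differentiable, with derivative $\partial_mF(a)+z\,\partial_mF(b)$. By (B1), this proves the proposition.

We may assume $v_n\ne0$ and, passing to a subsequence, $v_n/|v_n|\to c$. By continuity we may take $\lambda_n,\lambda_n'$ to be multicurves.

Fix $\eta>0$ and take $\alpha$ from Lemma 3.1 for $(c,\lambda,\eta)$. Choose tangential representatives $\alpha_n$ of $v_n$, supported in a fixed compact set, with $\alpha_n/|v_n|\to\alpha$ smoothly. This is possible because the normal part is removed by a pointwise formula.

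Normalise the holonomies so that $j_n\to j$. Choose a generic $x_0\in\mathbb H^2$, so that it lies on no leaf and the segments $k_n=[x_0,j_n(\gamma)x_0]$ avoid the points where $\lambda_n$ crosses $\lambda_n'$. Let $k=\lim k_n$.

*Step 1: a change of gauge.* By the definition of $v_n$, there is a piecewise smooth $\mathfrak{sl}_2\mathbb R$-valued section $\sigma_n$ over $(S,m_n)$ with
$$d\sigma_n=X\,d\lambda_n'-X\,d\lambda_n-\alpha_n .$$
Parametrise the segments $k_n$ by $[0,1]$. The two transverse measures have the same limit, so $\sigma_n-\sigma_n(x_0)\to0$ boundedly and almost everywhere along $k_n$.

For the same reason, $(\mathrm{Ad}\,j_n(\gamma')-1)\sigma_n(x_0)\to0$ for every $\gamma'\in\pi_1S$. Since $\mathrm{Ad}\,j$ has no invariant vector, $\sigma_n(x_0)\to0$. Thus $\sigma_n\to0$ boundedly and almost everywhere along $k_n$.

*Step 2: $\sigma_n$ almost commutes with $X$ on the leaves.* Off the leaves, $\sigma_n/|v_n|=s_g$ for a function $g=g_n$. This function is continuous, because the jumps of $\sigma_n$ are tangential. Put $\psi_n=\alpha_n(X)\cdot X^\perp/|v_n|$. By (3.1),
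$$g''-g=-\psi_n+\mu\ \text{ along }\lambda_n,\qquad g''-g=-\psi_n-\mu'\ \text{ along }\lambda_n'. \tag{4.2}$$
Here $\mu,\mu'$ are positive measures carried by the crossing points. The mass at a crossing is the weight of the other leaf times the sine of the angle.

Choose $M$ with $|\psi_n|\le M$ for all $n$. Call a bounded sequence $x_n\in|\tilde\lambda_n|\cup|\tilde\lambda_n'|$ *central* if all its limit points lie on $|\tilde\lambda|$. Limits of leaves of $\lambda_n$ or $\lambda_n'$ cannot cross $\lambda$. So the leaves through a central sequence accumulate only on leaves of $\tilde\lambda$. It follows that $|\psi_n(x_n)|\le\eta+o(1)$, and that moving a bounded distance along the leaves preserves centrality.

By (4.2), $g\le\frac12e^{-|t|}*\psi_n$ on $\lambda_n$, and $g\ge\frac12e^{-|t|}*\psi_n$ on $\lambda_n'$. So $g\le M$ on $\lambda_n$ and $g\ge-M$ on $\lambda_n'$. Along central sequences the same bounds hold with $\eta+o(1)$ in place of $M$.

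We now prove the opposite bounds. The minimum of $g$ on a closed leaf of $\lambda_n$ occurs either at a crossing point, which lies on $\lambda_n'$, or at a point where $g=g''+\psi_n\ge\psi_n$. In both cases it is at least $-M$.

For a central sequence $x_n\in|\tilde\lambda_n|$, apply the same argument to $g+M\cosh t/\cosh T$ on the leaf segment $[-T,T]$ centred at $x_n$. This function is non-negative at the endpoints. We obtain
$$g(x_n)\ge-\eta-M/\cosh T-o(1)\quad\text{for every }T .$$
The argument on $\lambda_n'$ is symmetric. Hence $|g|\le M$ on both multicurves, and $|g|\le\eta+o(1)$ along central sequences.

Now (4.2) bounds $g''$ on one side by $2M$. Taylor's inequality on $[-1,1]$ gives $|g'|\le3M$, and likewise $|g'|\le 3\eta+o(1)$ along central sequences. We have $|[X,\sigma_n]|=|v_n|(g^2+g'^2)^{1/2}$, and the transverse measures on $k_n$ converge to that of $\lambda$ on $k$. Therefore
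$$\int_{k_n}|[X,\sigma_n]|\,d(\lambda_n+\lambda_n')\le\big(8\eta\,\lambda(k)+o(1)\big)|v_n|. \tag{4.3}$$

*Step 3: comparison of the cocycles.* Let $G_n,G_n'$ be the quakebend cocycles of $\lambda_n,\lambda_n'$, viewed as piecewise constant functions along $k_n$. Put $L=G_n'e^{-z\sigma_n}$. By equivariance of $\sigma_n$,
$$F(m_n,\lambda_n')=\operatorname{tr}\big(L(x_0)^{-1}L(\gamma x_0)\,j_n(\gamma)\big).$$

Between leaves, $L^{-1}dL=z\alpha_n+O(|\sigma_n||\alpha_n|)$. At a leaf of weight $w$, $L$ is multiplied on the right by
$$e^{z\sigma_n}e^{zwX}e^{-z(\sigma_n+wX)}=1+O(w|[X,\sigma_n]|)\quad\text{for }\lambda_n',$$
$$e^{z\sigma_n}e^{-z(\sigma_n-wX)}=e^{zwX}+O(w|[X,\sigma_n]|)\quad\text{for }\lambda_n .$$
A common leaf counts as two consecutive crossings. Expanding the ordered product and using Step 1 and (4.3), we get
$$L(x_0)^{-1}L(\gamma x_0)=\Big(1+z\int_{k_n}\mathrm{Ad}(G_n)\alpha_n+R_n\Big)G_n(\gamma x_0),$$
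where $|R_n|\le(c_1\eta+o(1))|v_n|$ and $c_1$ is independent of $\eta$.

So the left side of (4.1), divided by $|v_n|$, equals
$$z\operatorname{tr}\Big(\Big(\int_k\mathrm{Ad}(G)\alpha\Big)\rho_z(\gamma)\Big)+O(\eta)+o(1).$$
By Lemma 3.2, this is $z\,\partial_mF(c)+O(\eta)+o(1)$. Since $\eta$ is arbitrary, (4.1) follows. ∎

Write $D=D^i$. If $\lambda$ is a multicurve, Lemma 3.2 with $\eta=0$ represents $Dc$ by $\mathrm{Ad}(G)\pi^*\alpha$. So $D$ preserves the non-degenerate pairing $\int\alpha\wedge\alpha'$. By continuity it does so for all $\lambda$.

Hence $D$ is injective, and it is an isomorphism by dimension. It follows that $\mathrm{Gr}$ is a $C^1$ diffeomorphism. We can therefore define a continuous function on $T\mathcal P$ by
$$\mathcal H\big(D(a+ib)\big)=\varpi(a,b).$$
If $\alpha=\alpha_a+i\alpha_b$ with $\alpha_a,\alpha_b$ tangential, then
$$\varpi(a,b)=\frac1{2i}\int_S\alpha\wedge\bar\alpha . \tag{4.4}$$

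## 5. Deformations that fix the conformal structure

**Proposition 5.1.** *If $v\in T_Z\mathcal P$ is tangent to the fibre of $\mathcal P\to\mathcal T$, then $\mathcal H(v)\le0$. The inequality is strict if $v\ne0$ and $Z$ is grafted along a multicurve.*

*Proof.* By continuity it suffices to treat multicurves. Trivialise by $\mathrm{Ad}(G)$. The flat bundle over $Z$ becomes the pullback of the Fuchsian one, with connection
$$d_\lambda=d+i\theta[X,\cdot]=d-\theta\,X\times .$$
Let $\dagger$ be conjugation with respect to $\mathfrak{sl}_2\mathbb R$. It conjugates tangential components and sends a normal component $f$ to $-\bar f$. We have
$$(d_\lambda s)^\dagger=d_\lambda s^\dagger+2\theta\,X\times s^\dagger. \tag{5.1}$$

The vector $v$ is a holomorphic quadratic differential $\phi(w)dw^2$. The corresponding variation of holonomy is represented by a constant multiple of $\phi(w)\,dw\otimes(\zeta-w)^2\partial_\zeta$, which is the linearisation of the Schwarzian equation [Hu].

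By (2.1), the parabolic vector fields fixing the endpoint of the ray in direction $\nu$ are the multiples of $e_1+ie_2$. So in a positive orthonormal coframe $(e^1,e^2)$ for the Thurston metric, this representative is
$$\omega=\varphi\,(e^1+ie^2)\otimes(e_1+ie_2),$$
with $\varphi$ bounded.

Write $v=D(a+ib)$ and choose $\alpha=\alpha_a+i\alpha_b$ by Lemma 3.1 with $\eta=0$. Both $\pi^*\alpha$ and $\pi^*\bar\alpha=(\pi^*\alpha)^\dagger$ are $d_\lambda$-closed. Also $\omega=\pi^*\alpha+d_\lambda s$ for a Lipschitz section $s$, which is bounded by Lemma 2.1.

Put $f=s\cdot\nu$, and take $e_1=X$ on $B$. Stokes' theorem, (4.4) and (5.1) give
$$\begin{aligned}\mathcal H(v)&=\frac1{2i}\int_Z\omega\wedge(\omega-d_\lambda s)^\dagger\\&=-2\int_Z|\varphi|^2+i\int_B\varphi\,(e_1+ie_2)\cdot(e_1\times s^\dagger)\\&=-2\int_Z|\varphi|^2-\int_B\varphi\bar f .\end{aligned}$$

On each circle of a grafting cylinder, $\alpha(e_1)$ is parallel to $e_1$. So the $e_2$ and $\nu$ components of $d_\lambda s(e_1)=\omega(e_1)-\alpha(e_1)$ are
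$$s_2'-if=i\varphi,\qquad f'+is_2=0 .$$
Thus $f''-f=\varphi$ on each circle, and $\|f\|_{L^2(B)}\le\|\varphi\|_{L^2(B)}$. Therefore $\mathcal H(v)\le-\int_Z|\varphi|^2$. ∎

## 6. An inequality for convex domains

We return to the setting of §1. Fix $N=\mathbb H^3/\Gamma_\tau$ and $u\in T_\tau\mathcal T(S)$. Let $W_\varepsilon$ be the closed $\varepsilon$-neighbourhood of $C$.

In this section, $W\supset C$ is a domain with smooth strictly convex boundary $\Sigma$, which is a small perturbation of some $W_\varepsilon$ and equals it outside a compact set. The surface $\Sigma$ has finite area, and its ends are equidistant from totally geodesic cusps. The lift of $W$ to $\mathbb H^3$ has uniformly smooth boundary.

Let $n$ be the outward normal. Put $\mathrm{II}(U,U')=\nabla_Un\cdot U'$, which is positive definite, and $H=\operatorname{tr}\mathrm{II}$.

For an $E$-valued 1-form on $W$, put
$$\operatorname{tr}\omega=\sum e_j\cdot\omega(e_j),\qquad \operatorname{sk}\omega=\sum e_j\times\omega(e_j),\qquad \beta(\omega)=\tfrac1{2i}\,\omega\wedge\bar\omega .$$
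If $\omega$ is closed, substituting (2.2) gives
$$\operatorname{div}\operatorname{sk}\omega=-2i\operatorname{tr}\omega,\qquad d\beta(\omega)=\Big(\sum_{j,l}\omega_{jl}\bar\omega_{lj}-|\operatorname{tr}\omega|^2\Big)\mathrm{vol}.$$
So a closed symmetric form, meaning one with $\operatorname{sk}\omega=0$, is traceless and satisfies
$$d\beta(\omega)=|\omega|^2\,\mathrm{vol}. \tag{6.1}$$
Also, by (2.1), $\operatorname{sk}(ds)=\operatorname{curl}s-2is$.

**Lemma 6.1.** *The class $u$ has a closed symmetric representative $\omega_0$ on $N$ that is bounded with all derivatives and lies in $L^2(W)$.*

*Proof.* We use a version of the visual extension (compare [M1, Appendix B]). Represent $u$ by a bounded invariant Beltrami differential $\mu$, and let $v$ be a continuous vector field on $\hat{\mathbb C}$ with $\bar\partial v=\mu$. The cocycle of $u$ is $\gamma\mapsto v-\gamma_*v$.

Let $K(x)\in\mathfrak g$ be the $L^2$-projection of $v$ to $\mathfrak g$ for the visual metric at $x$. By naturality, $\omega_0=dK$ represents $u$.

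The map $v\mapsto dK(x)$ is $SO(3)$-equivariant and vanishes on $\mathfrak g$. Vector fields on the sphere contain the irreducible complex representations of dimensions $3,5,7,\dots$ once each, the first being $\mathfrak g$. So $dK(x)$ lies in the 5-dimensional summand of symmetric traceless tensors.

In every visual metric, $v$ is within $O(\|\mu\|_\infty)$ of $\mathfrak g$ in the supremum norm. Hence $\omega_0$ and all its derivatives are bounded.

Let $r:W\to C$ be the nearest point retraction, and put $\chi_n=\max(0,1-d(r(\cdot),C_n))$ with $C_n$ from (B4). These functions have compact support and tend to 1. Since $W\setminus C$ has finite volume, $\int_W|d\chi_n|^2$ is bounded. By (6.1) and Stokes' theorem,
$$\|\chi_n\omega_0\|_{L^2}^2\le\int_\Sigma|\beta(\omega_0)|+\mathrm{const}\cdot\|\omega_0\|_\infty\|d\chi_n\|_{L^2}\|\chi_n\omega_0\|_{L^2}.$$
So $\|\chi_n\omega_0\|_{L^2}$ is bounded. ∎

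For an $E$-valued 1-form $\omega$ on $\Sigma$, let $\operatorname{tr}_\Sigma\omega$ be its tangential trace and let $\omega_n=\omega\cdot n$. Define
$$I(\Sigma,\omega)=\int_\Sigma\beta(\omega)+\int_\Sigma\Big(\frac{|\operatorname{tr}_\Sigma\omega|^2}{H}+\mathrm{II}^{-1}(\omega_n,\bar\omega_n)\Big)dA .$$

**Proposition 6.2.** *If $\omega$ is a smooth, closed, compactly supported form on $\Sigma$ representing $u|_\Sigma$, then $\|u\|_C^2\le I(\Sigma,\omega)$.*

*Proof.* Write $\omega=\omega_0|_\Sigma+d\sigma$. By Lemma 2.1 and (2.1), $\sigma$ is bounded with all derivatives. Extend it, with the same bounds, to a section supported in a collar of $\Sigma$. Extend $\omega$ to $W$ as $\omega_0+d\sigma$.

The collar has finite volume. So $\omega\in L^2(W)$, and $-\operatorname{sk}\omega=F_1+iF_2$ lies in every Sobolev space $H^l(W)$.

*Step 1: making the form symmetric.* We seek $s=p+iq$ with $\operatorname{sk}(\omega+ds)=0$, that is,
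$$\operatorname{curl}p+2q=F_1,\qquad\operatorname{curl}q-2p=F_2. \tag{6.2}$$
Denote tangential parts along $\Sigma$ by a subscript $T$. Consider the smooth real vector fields $p$ on $W$ with compact support, possibly meeting $\Sigma$, and with $\operatorname{div}_\Sigma p_T=0$. Let $\mathcal V$ be their completion in the norm $(\|p\|^2+\|\operatorname{curl}p\|^2)^{1/2}$.

The Riesz representation theorem gives $p\in\mathcal V$ such that
$$\langle\operatorname{curl}p,\operatorname{curl}p'\rangle+4\langle p,p'\rangle=\langle F_1,\operatorname{curl}p'\rangle-2\langle F_2,p'\rangle\quad\text{for all }p'\in\mathcal V .$$
Put $q=(F_1-\operatorname{curl}p)/2$. Then (6.2) holds, and $\langle q,\operatorname{curl}p'\rangle=\langle\operatorname{curl}q,p'\rangle$ for all $p'\in\mathcal V$. Taking $p'_T=n\times\nabla g$ with $g\in C_c^\infty(\Sigma)$ shows that $\operatorname{div}_\Sigma q_T=0$ weakly.

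Next we prove regularity. By (6.2), $\operatorname{div}p=-\frac12\operatorname{div}F_2$ and $\operatorname{div}q=\frac12\operatorname{div}F_1$. Suppose $p,q\in H^l$, where $l\ge0$. Then $\operatorname{curl}p$ lies in $H^l$ and is divergence-free, so
$$\operatorname{curl}_\Sigma p_T=n\cdot\operatorname{curl}p\in H^{l-1/2}.$$
The system $(\operatorname{div}_\Sigma,\operatorname{curl}_\Sigma)$ is elliptic, so $p_T\in H^{l+1/2}$ locally. Regularity for the div–curl system with prescribed tangential trace [Sc] gives $p\in H^{l+1}$ locally. The same argument applies to $q$.

These local estimates are uniform on balls of a fixed radius in the universal cover. Integrating their squares over the centres in a fundamental domain gives $p,q\in H^{l+1}(W)$.

So $s$ lies in every $H^l(W)$, which justifies the integrations by parts below. Taking $p'=p$ and using $\operatorname{div}(p\times q)=q\cdot\operatorname{curl}p-p\cdot\operatorname{curl}q$, we have
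$$\operatorname{div}_\Sigma s_T=0,\qquad\int_\Sigma n\cdot(p\times q)=0. \tag{6.3}$$

The form $\omega+ds$ is closed, symmetric and in $L^2(W)$. By (6.1) and Stokes' theorem on the complete manifold with boundary $W$,
$$\|u\|_C^2\le\int_W|\omega+ds|^2=\int_\Sigma\beta(\omega+ds). \tag{6.4}$$

*Step 2: the boundary term.* Let $(e_1,e_2,n)$ be a positive orthonormal frame along $\Sigma$. For a closed form $\vartheta$ on $\Sigma$, put
$$\delta(\vartheta)=e_1\times\vartheta(e_2)-e_2\times\vartheta(e_1)=(\operatorname{tr}_\Sigma\vartheta)\,n-\vartheta_n^\sharp .$$
By (2.1) and (2.2), $\vartheta\wedge\overline{ds}=-d(\vartheta\cdot\bar s)-2i\,\delta(\vartheta)\cdot\bar s\,dA$. Hence, for $\vartheta=\omega$ or $ds$,
$$\frac1{2i}\int_\Sigma\vartheta\wedge\overline{ds}=-\int_\Sigma\delta(\vartheta)\cdot\bar s .$$

Write $s=s_T+fn$. Formula (2.1) gives
$$\operatorname{tr}_\Sigma ds=\operatorname{div}_\Sigma s_T+Hf,\qquad (ds)_n(U)=df(U)-\mathrm{II}(U,s_T)+i\,n\cdot(U\times s_T).$$
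Therefore
$$\delta(ds)\cdot\bar s=H|f|^2+\mathrm{II}(s_T,\bar s_T)+\bar f\operatorname{div}_\Sigma s_T-df(\bar s_T)+2n\cdot(p\times q).$$
The last three terms integrate to zero by (6.3). Thus
$$\int_\Sigma\beta(\omega+ds)=\int_\Sigma\beta(\omega)-\int_\Sigma\Big(2\operatorname{Re}\big(\delta(\omega)\cdot\bar s\big)+H|f|^2+\mathrm{II}(s_T,\bar s_T)\Big).$$
Completing the square in $f$ and $s_T$ bounds this by $I(\Sigma,\omega)$. Now apply (6.4). ∎

**Corollary 6.3.** *The inequality $\|u\|_C^2\le I(\Sigma_\varepsilon,\omega)$ holds for $\Sigma_\varepsilon=\partial W_\varepsilon$ and every bounded, measurable, closed, compactly supported form $\omega$ representing $u|_{\Sigma_\varepsilon}$.*

*Proof.* The surface $\Sigma_\varepsilon$ is $C^{1,1}$, with principal curvatures in $[\tanh\varepsilon,\coth\varepsilon]$ almost everywhere [EM]. It is smooth outside a compact set. Write it as a graph over a nearby smooth surface, and mollify the graphing function on a compact set.

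The second fundamental form is affine in the second derivatives of this function, with coefficients continuous in its 1-jet. So the resulting smooth surfaces have $\mathrm{II}\ge\tanh\varepsilon-o(1)$. They converge in $C^1$, and their second fundamental forms converge boundedly and almost everywhere.

Write $\omega$ as a smooth closed form plus the differential of a compactly supported Lipschitz section, and mollify that section. Now apply Proposition 6.2 and dominated convergence. ∎

## 7. Proof of Theorem 3

By §4, the map $\tau\mapsto(m(\tau),\lambda(\tau))$ is $C^1$. Working on all components of $S$ at once, write
$$u|_S=dZ(u)=D(a+ib).$$
Then $dm(u)=a$ and $dm(iu)=-b$. So we must prove
$$\sum_j\varpi(a_j,b_j)=\varpi(a,b)\ge\|u\|_C^2. \tag{7.1}$$

Fix $\eta\in(0,1)$, and choose $\alpha=\alpha_a+i\alpha_b$ by Lemma 3.1. By Lemma 3.2, $u|_S$ is represented by
$$\omega=\mathrm{Ad}(G)(\pi^*\alpha+iY\theta),$$
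where $Y$ is now complex, $Y\cdot X=0$ and $|Y|\le4\eta$.

We regard $\omega$ as a form on $\Sigma_\varepsilon$, through the bi-Lipschitz parametrisation $y\mapsto G(y)\exp_{\pi(y)}(\varepsilon\nu)$. Transport frames by $G$ and by Levi-Civita transport along the normal. The differentials of this parametrisation and of the unit normal are then
$$\cosh\varepsilon\,d\pi+\sinh\varepsilon\,\theta\,e_2\qquad\text{and}\qquad\sinh\varepsilon\,d\pi+\cosh\varepsilon\,\theta\,e_2 .$$
By (2.1), flat transport along the normal is $T_\varepsilon=\exp(-i\varepsilon\,\nu\times)=1+O(\varepsilon)$. It preserves normal components.

Below, the constants in $O_\alpha$ may depend on $\alpha$. Those in $O$ depend on neither $\alpha$ nor $\eta$.

*Off $B$.* Both principal curvatures equal $\tanh\varepsilon$, and $\omega(e_l)=T_\varepsilon\alpha(e_l)/\cosh\varepsilon$. Since $\alpha$ is tangential and traceless, $\omega_n=0$ and $\operatorname{tr}_\Sigma\omega=O_\alpha(\varepsilon)$. Since $|\lambda|$ has zero area, (4.4) shows that this region contributes
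$$\varpi(a,b)+O_\alpha(\varepsilon)$$
to $I(\Sigma_\varepsilon,\omega)$.

*On $B$.* Since $|\lambda|$ has zero area, $d\pi$ has rank one almost everywhere on $B$, with image $\mathbb RX$. So $B\subset\Sigma_\varepsilon$ has area $O(\varepsilon)$. The unit vectors $e_1$ along the leaves and $e_2$ across them are principal directions, with curvatures $\tanh\varepsilon$ and $\coth\varepsilon$. Moreover
$$\omega(e_1)=\frac{T_\varepsilon\alpha(X)}{\cosh\varepsilon},\qquad\omega(e_2)=\frac{i\,T_\varepsilon Y}{\sinh\varepsilon}.$$
Consequently
$$\omega(e_1)=O_\alpha(1)\,e_1+O(\eta)+O_\alpha(\varepsilon),\qquad\omega_n(e_1)=0,$$
$$|\omega(e_2)|=O(\eta/\varepsilon),\qquad\omega(e_2)\cdot e_1=O(\eta).$$
The three integrands in $I$ are
$$\operatorname{Im}\big(\omega(e_1)\cdot\overline{\omega(e_2)}\big),\qquad\frac{|\operatorname{tr}_\Sigma\omega|^2}{\tanh\varepsilon+\coth\varepsilon},\qquad\tanh\varepsilon\,|\omega_n(e_2)|^2 .$$
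Each is $O(\eta^2/\varepsilon)+O_\alpha(1)$. So $B$ contributes $O(\eta^2)+O_\alpha(\varepsilon)$.

Corollary 6.3 now gives
$$\|u\|_C^2\le\varpi(a,b)+O(\eta^2)+O_\alpha(\varepsilon).$$
Let $\varepsilon\to0$ and then $\eta\to0$. This proves (7.1).

Finally, suppose $u\neq0$ and $\tau$ is not Fuchsian. Since $Z$ is a section, $dZ(u)\ne0$, so the cohomology class of $u$ is non-zero. The interior of $C$ is homotopy equivalent to $N$. By Poincaré duality, some compactly supported closed $E$-valued 2-form on it pairs non-trivially with $u$. The Cauchy–Schwarz inequality then gives $\|u\|_C>0$. ∎

## 8. Global uniqueness

**Lemma 8.1.** *Let $S$ be connected and $z=t+ih$ with $h\ge0$. If $d\Phi_z(a,b)=0$, then $\varpi(a,b)\le0$. The inequality is strict if $h>0$, $\lambda$ is a multicurve and $(a,b)\ne0$.*

*Proof.* Let $R$ be the derivative of the symplectic map $\mathrm{Eq}_{t\lambda}$ at $m$. Let $D'$ be the map $D$ at $(\mathrm{Eq}_{t\lambda}m,h\lambda)$. By Proposition 4.1,
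$$d\mathrm{Gr}_z(a,b)=D'\big(R(a+tb)+ihRb\big).$$
If $h=0$, the hypothesis says that $a+tb=0$, so $\varpi(a,b)=0$. If $h>0$, it says that this vector is tangent to the fibre of $\mathcal P\to\mathcal T$. The value of $\mathcal H$ on it is $h\varpi(a,b)$, so Proposition 5.1 applies. ∎

**Lemma 8.2.** *Let $f$ be a locally uniform limit of homeomorphisms $f_n:\mathbb R^d\to\mathbb R^d$. If a fibre of $f$ has an isolated point, then that fibre is a single point.*

*Proof.* Suppose $x$ is isolated in its fibre and $f(x')=f(x)$ with $x'\ne x$. Choose a closed ball $U$ about $x$ with $x'\notin U$ and $f(x)\notin f(\partial U)$. There is an open ball $U'$ about $f(x)$ that, for large $n$, misses $f_n(\partial U)$ and contains $f_n(x)$ and $f_n(x')$. By connectedness, $U'\subset f_n(U)$. This contradicts the injectivity of $f_n$. ∎

### Proof of Theorem 1

We may assume $\dim\mathcal T(S)>0$. For $u\in T_\tau\mathcal T(S)$, we use the notation $(a_j,b_j)$ of §7. If $u\ne0$, some $(a_j,b_j)$ is non-zero.

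**(a)** The map $\Psi_{\mathbf z}$ is $C^1$ by §4. Suppose $u\ne0$ and $d\Psi_{\mathbf z}(u)=0$. By Lemma 8.1, every $\varpi(a_j,b_j)$ is non-positive. If $\tau$ is not Fuchsian, this contradicts Theorem 3. If $\tau$ is Fuchsian, then $\lambda(\tau)$ is a multicurve, so some $\varpi(a_j,b_j)$ is negative. This contradicts (7.1). Hence $\Psi_{\mathbf z}$ is a local diffeomorphism.

For a multicurve $\lambda$, the surfaces $\Phi_i(m,\lambda)$ and $\Phi_z(m,\lambda)$ differ only in their grafting cylinders. Map one to the other by the identity off the cylinders and by $x+iy\mapsto x+zy$ on them. The dilatation of this map depends only on $z$. By continuity, the resulting bound on Teichmüller distance holds for all $\lambda$.

Since $\Phi_i(m(\tau),\lambda(\tau))=\tau$, the map $\Psi_{\mathbf z}$ is at bounded distance from the identity. It is therefore proper, and so a covering map. As $\mathcal T(S)$ is simply connected, it is a diffeomorphism.

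**(b)** We first show that every $\Psi_{\mathbf z}$ is a locally uniform limit of homeomorphisms. If all $z_j$ are finite, this follows from (a) by continuity.

To handle $z_j=\infty$, fix $m_0\in\mathcal T(S_j)$ and define a homeomorphism $\Theta_t:\mathcal T(S_j)\to\mathcal{ML}(S_j)$ by $\Theta_t(\mathrm{Eq}_{t\mu}m_0)=\mu$, for $t>0$. By (2.3),
$$\big|i\big(\Theta_t\Phi_t(m,\lambda),\gamma\big)-i(\lambda,\gamma)\big|\le\frac{\ell_\gamma(m)+\ell_\gamma(m_0)}t .$$
So $\Theta_t\Phi_t\to\Phi_\infty$ locally uniformly as $t\to\infty$. Limits of homeomorphisms form a class that is closed under locally uniform limits and under composition with homeomorphisms. This proves the assertion.

By Lemma 8.2, it remains to show that a non-Fuchsian $\tau$ is isolated in its fibre. Otherwise there are $\tau_n\to\tau$ in the fibre, distinct from $\tau$, whose directions from $\tau$ converge to a unit vector $u$.

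If $z_j$ is finite, then $d\Phi_{z_j}(a_j,b_j)=0$, so $\varpi(a_j,b_j)\le0$ by Lemma 8.1. If $z_j=\infty$, then $\lambda_j(\tau_n)=\lambda_j(\tau)$, so $b_j=0$. Hence $\sum\varpi(a_j,b_j)\le0$, contradicting Theorem 3.

The statement about open embeddings follows by invariance of domain.

**(c)** Theorem 3 shows that $dm$ is invertible at non-Fuchsian points. By (b), a fibre of $m$ containing a non-Fuchsian point is a single point.

Any other fibre is countable. Indeed, $\tau=\mathrm{gr}_{\lambda(\tau)}m(\tau)$, and $\lambda$ takes only countably many values at Fuchsian points. A non-empty countable closed subset of $\mathbb R^d$ has an isolated point. So $m$ is injective by Lemma 8.2.

Now suppose $m(\tau)$ stays in a compact set. An essential closed loop on the convex hull boundary in $\mathbb H^3$ projects to an essential non-peripheral loop on $S$. So the injectivity radius in (B5) is at least half the systole of $m(\tau)$, and the length of $\lambda(\tau)$ is bounded.

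This bound extends to Fuchsian points by continuity. They are nowhere dense, because squared traces are holomorphic, are not all constant, and are real at Fuchsian points.

Thus $\lambda(\tau)$, and with it $\tau=\mathrm{gr}_{\lambda(\tau)}m(\tau)$, stays in a compact set. So $m$ is proper. By invariance of domain, it is a homeomorphism onto $\mathcal T(S)$. ∎

### Proof of Corollary 2

We use the ending lamination theorem [BCM, Bow]. It says that an orientation-preserving homeomorphism matching cusps, ending laminations and marked conformal boundaries is homotopic to an isometry that respects the markings of the ends. If there is no geometrically finite end, this is already the assertion.

Otherwise write $N=\mathbb H^3/\Gamma_\tau$, and let $\tau'\in\mathcal T(S)$ be the conformal boundary of $N'$, marked by $f$. A quasiconformal deformation is induced by a bi-Lipschitz homeomorphism of the 3-manifolds, so it preserves cusps and ending laminations. The ending lamination theorem therefore identifies the marked manifold $N'$ with $\mathbb H^3/\Gamma_{\tau'}$.

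In case 1, Theorem 1(c) gives $\tau'=\tau$. In case 2, the same follows from Theorem 1(b) with $z_j\in\{\infty,0,i\}$. ∎

### Proof of Corollary 4

By Theorem 1(b), $A$ is open and $\tau$ is a continuous function of $\xi$. It solves the $C^1$ equation
$$V_{\lambda(\tau)}(m(\tau))-\sum_p\xi_pV_{\mu_p}(m(\tau))=0 .$$
The derivative of the left side in $\tau$ is $u\mapsto b$, which is invertible by Theorem 3. So $\tau(\xi)$ is $C^1$, and $u=d\tau(\dot\xi)$ has $b=\sum\dot\xi_pV_{\mu_p}$.

The vectors $V_{\mu_p}$ are linearly independent, because $\mu\mapsto V_\mu$ is injective and is linear on the cone spanned by the $\mu_p$. So $u\ne0$ when $\dot\xi\ne0$. By (B3) and (7.1),
$$\sum_p\dot\xi_p\dot\ell_p=-\varpi(a,b)\le-\|u\|_C^2<0 .\qquad∎$$
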